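\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defe}[thm]{Definition}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\git}{/\!\!/}
\newcommand{\tO}{\widetilde{\Omega}}
\DeclareMathOperator{\GL}{GL}
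\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\title{Polynomial count and Tate cohomology for character varieties of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the representation variety of a punctured surface group in a connected reductive group is polynomial count after a finite base change. No hypothesis is placed on the centre, the characteristic, or the conjugacy classes at the punctures. For semisimple classes over $\bC$, we prove that the GIT quotient is polynomial count and of Hodge--Tate type, with no genericity assumption. This includes the singular character variety of a closed surface, for every reductive group and every genus.
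\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}

\subsection{Overview}
Hausel, Letellier and Rodriguez-Villegas showed that generic $\GL_n$-character varieties have a polynomial number of points over finite fields \cite{HRV,HLRV}. Several papers extend this to other reductive groups with connected centre. Bridger and Kamgarpour treat the character stack of a closed surface \cite{BK}. Kamgarpour, Nam and Pusk\'as treat character varieties with \emph{regular monodromy} in very good characteristic \cite{KNP}: each class is strongly regular semisimple or regular unipotent, and both kinds occur. Giannini, Kamgarpour, Nam and Whitbread treat generic tuples of strongly regular classes \cite{GKNW}. The last two papers predict that the hypothesis on the centre is unnecessary, and \cite{GKNW} predicts the same for regularity.

There is also a geometric approach. Mellit used cell decompositions to prove that generic semisimple $\GL_n$-character varieties are of Hodge--Tate type \cite{Mellit}. Su recently proved the $P=W$ conjecture for every connected complex reductive group and generic closures of conjugacy classes \cite{Su}. Su's proof uses such cells for general groups, following Mellit and de Amorin (see \cite[\S1.4]{Su}). Non-generic data are expressly excluded there.

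Without genericity there are reducible representations, and the point count of the stack no longer gives that of the GIT quotient. The basic example is the character variety of a closed surface. Its $E$-polynomial has been computed for $\SL_2$, $\SL_3$ and closely related groups \cite{LMN,MM,BH}, and for the identity component in genus one \cite{FS}; see \cite{Zamora} for a recent survey. We know of no earlier result showing that it is polynomial count for general reductive groups.

In this paper we remove every hypothesis on the centre, the characteristic and the classes from the polynomiality theorem of \cite{KNP}. We then prove polynomiality for the GIT quotient itself, for arbitrary semisimple classes in characteristic zero. Both results are proved for each cohomology group separately.

\subsection{Representation varieties and Tate varieties}
Let $k$ be an algebraically closed field and $G$ a reductive group over $k$. Reductive groups need not be connected unless we say so. Fix $g,n\geq0$ and conjugacy classes $C_1,\dots,C_n$ of $G$. Put $Y=G^{2g}\times\prod_j C_j$ and define
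\[
f:Y\to G,\qquad f(a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n)=[a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_n .
\]
The \emph{representation variety} is $\bR=f^{-1}(1)$. Its points are representations of the fundamental group $\Gamma$ of a surface of genus $g$ with $n$ punctures.

Fix a prime $\ell$ invertible in $k$. Any variety is defined over a finitely generated subfield $k_0\subset k$, and we allow ourselves to enlarge $k_0$ at any time.

\begin{defe}
An $\ell$-adic Galois module over $k_0$ is \emph{Tate} if, after enlarging $k_0$, it is an iterated extension of modules $\Ql(j)$ with $j\in\bZ$. A variety $Y$ is \emph{Tate} if every $H^i_c(Y,\Ql)$ is Tate.
\end{defe}

A Tate variety is polynomial count after a finite base change. Over $\bC$, it is also of Hodge--Tate type (Lemma \ref{l:consequences}).

\subsection{Arbitrary monodromy}

\begin{thm}\label{t:R}
Suppose that $G$ is connected or that $\operatorname{char}k=0$. Then $\bR$ is Tate, for all $g,n\geq 0$ and all conjugacy classes $C_1,\dots,C_n$.
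\end{thm}

\begin{cor}\label{c:R}
Let $G$ be a connected reductive group over $\overline{\F}_p$, where $p$ is any prime, and let $Z$ be its centre. There are a finite field of definition $\F_q$ and a polynomial $P\in\bZ[t]$ such that
\[
|\bR(\F_{q^m})|=P(q^m)\qquad\text{for all }m\geq1 .
\]
If $G/Z$ acts on $\bR$ with finite stabilisers, then the number of $\F_{q^m}$-points of the orbit space (that is, of Frobenius-stable orbits) is also a polynomial in $q^m$ with integer coefficients. The same holds if some $C_j$ are replaced by their closures.
\end{cor}

A semisimple element that centralises a regular unipotent element is central. So $G/Z$ acts with trivial stabilisers when one class is strongly regular semisimple and another is regular unipotent. The corollary therefore contains the polynomiality theorem of \cite{KNP} and confirms the predictions recalled above. It also covers bad primes.

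\subsection{Singular character varieties}
Now let $k=\bC$ and let the $C_j$ be semisimple. Then $\bR$ is affine, and the \emph{character variety} is $\bX=\bR\git G$. Its \emph{Luna strata} are the loci on which the stabiliser of the closed orbit lies in a given conjugacy class.

\begin{thm}\label{t:X}
Let $G$ be a complex reductive group, let $g,n\geq0$, and let $C_1,\dots,C_n$ be any semisimple classes. Then $\bX$ and all its Luna strata are Tate.
\end{thm}

\begin{cor}\label{c:X}
The mixed Hodge structure on each $H^i_c(\bX)$ has only types $(j,j)$. Moreover, $\bX$ has a model over a finitely generated ring $A\subset\bC$, and there is $P\in\bZ[t]$, such that $|\bX(\F_q)|=P(q)$ for every homomorphism $A\to\F_q$. The same holds for every locally closed union of Luna strata, such as the irreducible locus when $G$ is connected.
\end{cor}

The case $n=0$ is $\Hom(\pi_1(\Sigma_g),G)\git G$, with all of its components.

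\subsubsection{Remarks}
\begin{enumerate}
\item The base change cannot be avoided; see \S\ref{s:base}.
\item We do not obtain a closed formula for $P$. In the range where they apply, the formulas of \cite{KNP,GKNW} remain more explicit.
\item We do not treat the GIT quotient when non-semisimple classes and positive-dimensional stabilisers in $G/Z$ occur together. Theorem \ref{t:X} also says nothing about a given small characteristic.
\end{enumerate}

\subsection{Methods and their sources}
To prove Theorem \ref{t:R}, we add a puncture with trivial monodromy, put a flag at every puncture, and cut the resulting variety into cells. This strategy is Mellit's \cite{Mellit}, and the cells go back to Deodhar \cite{Deodhar}. We derive them again in \S\ref{s:cells} because we need disconnected groups, non-generic data and all characteristics. In \S\ref{s:unip} we pass back to individual classes, by a variant of Lusztig's argument in \cite[\S24]{Lu86}.

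The main new work is the passage from $\bR$ to $\bX$. As in \cite{LMN,BH}, we subtract the contribution of representations with large stabiliser. To do this for all groups we must show that the fibres of $\bR\to\bX$ are Tate, and we must control how they vary along a stratum. In \S\ref{s:moment} we solve the linear version of the first problem, for every symplectic representation. The recursion there is of the kind used for nullcones in \cite{Kirwan,CP}; for quivers, related polynomial counts are in \cite{BSV}. In \S\ref{s:luna} we treat the non-linear problem in families and finish by an induction over centralisers. This induction is the reason for allowing disconnected groups.

\subsection{Notation}
Varieties are reduced but may be reducible. A \emph{stratification} is a finite partition $Y=Y_1\sqcup\dots\sqcup Y_r$ in which every $Y_1\cup\dots\cup Y_i$ is closed. Torsors and affine bundles are \'etale locally trivial. We write $G^\circ$ for the identity component of $G$, and $B=TU$ for a Borel subgroup of $G^\circ$, with maximal torus $T$ and unipotent radical $U$. The opposite of $U$ is $U^-$.

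\section{Recollections on Tate varieties}\label{s:tate}
This section collects the formal properties that we use throughout.

\subsection{Permanence}
Tate modules are closed under subquotients, extensions and tensor products. Hence products of Tate varieties are Tate, as are open and closed subsets of a Tate variety. Affine spaces and tori are Tate, and so are linear algebraic groups, by the Bruhat decomposition. Universal homeomorphisms do not change cohomology.

\begin{lem}\label{l:perm}
\begin{enumerate}
\item[(i)] If all strata of a stratification of $Y$ are Tate, so is $Y$. If $Y$ and all strata but one are Tate, so is the remaining stratum.
\item[(ii)] Let $Y'\to Y$ be an affine bundle or a torsor under a connected linear algebraic group. Then $Y'$ is Tate if and only if $Y$ is.
\item[(iii)] Let $Y'\to Y$ be a finite \'etale cover or a torsor under any linear algebraic group. If $Y'$ is Tate, so is $Y$. In particular, an associated bundle $K\times^{K'}Y$ over a homogeneous space $K/K'$ is Tate if $Y$ is.
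\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the long exact sequence of an open subset.

In (ii), let $F$ be the fibre. The structure group is connected, so it acts trivially on $H^*_c(F)$. The Leray spectral sequence thus has $E_2^{i,j}=H^i_c(Y)\otimes H^j_c(F)$, and $Y'$ is Tate if $Y$ is. Conversely, suppose that $H^i_c(Y)$ is not Tate, with $i$ maximal. The term $E_2^{i,2\dim F}$ is not Tate. It receives no differentials, and all differentials leaving it have Tate targets. So $Y'$ is not Tate.

For a finite \'etale cover, $H^*_c(Y)$ is a summand of $H^*_c(Y')$. A $K$-torsor is a $K^\circ$-torsor over a finite \'etale cover. This proves (iii).
\end{proof}

\subsection{Point counts and Hodge numbers}

\begin{lem}\label{l:consequences}
Let $Y$ be Tate.
\begin{enumerate}
\item[(i)] If $k=\overline{\F}_p$, there are $\F_q$ and $P\in\bZ[t]$ with $|Y(\F_{q^m})|=P(q^m)$ for all $m\geq 1$.
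\item[(ii)] If $k=\bC$, then $Y$ satisfies both conclusions of Corollary \ref{c:X}.
\end{enumerate}
\end{lem}

\begin{proof}
Let the coefficient of $t^j$ in $P$ be the multiplicity of $\Ql(-j)$ in $\sum_i(-1)^iH^i_c(Y)$. Only $j\geq0$ occur, since weights are non-negative. The trace formula gives (i). Over $\bC$, spread $Y$ out over a normal finitely generated ring $A$ with fraction field $k_0$, on which $\ell$ is invertible and the cohomology sheaves are lisse. The trace formula then gives the point count in (ii).

The claim about Hodge types is a standard use of $\ell$-adic Hodge theory; compare \cite{KL}. By \cite{Deligne}, $\mathrm{Gr}^W_mH^i_c(Y)$ is the cohomology of a complex whose terms are the groups $H^m$ of smooth projective varieties and whose maps are signed sums of pullbacks. Embed $k_0$ in a finite extension of $\mathbb{Q}_\ell$. By the functorial Hodge--Tate decomposition \cite{Faltings}, the Hodge--Tate weights of $\mathrm{Gr}^W_mH^i_c(Y)$ are its Hodge degrees. This module is Tate and pure of weight $m$. So it vanishes for odd $m$, and for even $m$ all its constituents are $\Ql(-m/2)$. Only the type $(m/2,m/2)$ can therefore occur.
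\end{proof}

\section{Cell decompositions}\label{s:cells}
Let $G$ be as in Theorem \ref{t:R}. We prove here that the representation variety with flags at the punctures is Tate.

\subsection{Standard maps}
For $w\in N_G(T)$, put $U_w=U\cap wU^-w^{-1}$ and $U^w=U\cap wUw^{-1}$. Multiplication gives isomorphisms $U_w\times U^w\simeq U$ and $U_w\times wT\times U\simeq BwB$. The double cosets $BwB$ stratify $G$. A \emph{cell} is a variety $\bA^a\times S$, where $S$ is a torus.

\begin{defe}
A morphism $\phi:Y'\to G$ is \emph{standard} if there are $w_1,\dots,w_r\in N_G(T)$, a homomorphism of tori $\chi:S\to T$, and an isomorphism $Y'\simeq\prod_iU_{w_i}\times\bA^a\times S$ under which
\[
\phi(v_1,\dots,v_r,z,\sigma)\in v_1w_1\cdots v_rw_r\,\chi(\sigma)\,U .
\]
\end{defe}

\subsubsection{}\label{s:move}
For $b\in B$ and $v\in U_w$, we can write $bvw=v'wb'$ uniquely with $v'\in U_w$ and $b'\in B$. The map $v\mapsto v'$ is the action of $b$ on $BwB/B$, so it is an automorphism. If $b$ has $T$-component $\tau$, then $b'$ has $T$-component $w^{-1}\tau w$. Thus a factor in $B$ that depends on the other coordinates can be moved to the right by a change of coordinates. In particular, if $\phi_1$ and $\phi_2$ are standard, so is $(y_1,y_2)\mapsto\phi_1(y_1)\phi_2(y_2)$.

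\begin{lem}\label{l:deodhar}
If $\phi$ is standard, then $\phi^{-1}(U)$ is stratified by cells.
\end{lem}

\begin{proof}
For a simple root $\alpha$, let $x_{\pm\alpha}(z)$ and $\dot s_\alpha$ be the images of the elementary matrices and of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ under the associated map $\SL_2\to G$. Using a reduced expression, write $v_iw_i$ as a product of factors $x_\alpha(z)\dot s_\alpha$, with independent coordinates $z$, followed by a constant that normalises $B$ and $T$.

Call a map from a cell to $N_G(T)$ \emph{monomial} if it is a constant times a homomorphism $S\to T$. We claim that the space of coordinates is stratified by cells on each of which the product has the form $u\,\nu\,u'$, where $u,u'$ are morphisms to $U$ and $\nu$ is monomial. We add one factor at a time. Constants that normalise $B$ and $T$ preserve this form.

Consider a factor $x_\alpha(z)\dot s_\alpha$. We have $u'x_\alpha(z)\dot s_\alpha=x_\alpha(z')\dot s_\alpha u''$ with $u''\in U$, where $z'-z$ is a function on the old cell. Take $z'$ as the new coordinate. If $\nu(\alpha)>0$, then $\nu x_\alpha(z')\dot s_\alpha\in U\nu\dot s_\alpha$. If $\nu(\alpha)<0$, we make two strata. On $z'=0$ the new monomial map is $\nu\dot s_\alpha$. On $z'\neq0$ we use
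\[
x_\alpha(z')\dot s_\alpha=x_{-\alpha}(1/z')\,\alpha^\vee(z')\,x_\alpha(-1/z'),
\]
and the new monomial map is $\nu\alpha^\vee(z')$. This proves the claim. The last factor $\chi(\sigma)$ also preserves the form.

On each cell, $u\nu u'\in U$ if and only if $\nu=1$. This locus is empty or is the product of an affine space and a coset of a closed subgroup of a torus. So it is a finite disjoint union of cells.
\end{proof}

\subsection{Handles and punctures}

\begin{lem}\label{l:handle}
The commutator map is standard on $Bw_1B\times Bw_2B$.
\end{lem}

\begin{proof}
Let $o$ be the base point of $G/U$. Let $a\in Un_1U$ and $b\in Un_2U$, where $n_i\in w_iT$. Put
\[
(x_0,\dots,x_4)=(o,\ ao,\ abo,\ aba^{-1}o,\ [a,b]o).
\]
The consecutive pairs $(x_{i-1},x_i)$ lie in the $G$-orbits of $(o,n_io)$, where $n_3=n_1^{-1}$ and $n_4=n_2^{-1}$. Chains starting at $o$ with this property are parametrised by $(v_i)\in\prod_{i=1}^4U_{n_i}$, through $x_i=g_io$ and $g_i=v_1n_1\cdots v_in_i$.

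Put $h=aba^{-1}$ and $h'=ha^{-1}h^{-1}$. The map $(a,b)\mapsto(h,h')$ is an automorphism of $G^2$, with inverse $a=h^{-1}h'^{-1}h$, $b=a^{-1}ha$. We have
\begin{equation}\label{eq:pairing}
h(x_0,x_1)=(x_3,x_2),\qquad h'(x_1,x_2)=(x_4,x_3).
\end{equation}
Conversely, take any such chain and any $h,h'$ satisfying \eqref{eq:pairing}. Then $ao=h^{-1}h'^{-1}x_3=x_1$, $abo=hx_1=x_2$, $aba^{-1}o=x_3$ and $[a,b]o=h'x_1=x_4$. So the chain is the one attached to $(a,b)$.

The solutions of \eqref{eq:pairing} are $h\in g_3U^{w_1}v_1^{-1}$ and $h'\in g_4U^{w_2}(g_1v_2)^{-1}$. We obtain an isomorphism
\[
Bw_1B\times Bw_2B\simeq\prod_{i=1}^4U_{n_i}\times U^{w_1}\times U^{w_2}\times T^2
\]
under which $[a,b]\in g_4U$. It remains to move the torus factors to the right, as in \S\ref{s:move}.
\end{proof}

\subsubsection{}
Let $s\in G$ be semisimple. After conjugating by $G^\circ$, we may assume that $s$ normalises $B$ and $T$ \cite[Theorem 7.5]{Steinberg}. The group $L=C_{G^\circ}(s)^\circ$ is reductive. It has a Borel subgroup $B_L=T_LU_L$, where $T_L=C_T(s)^\circ$ and $U_L=C_U(s)$ \cite[Theorem 1.8]{DM}. Define
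\[
\widetilde C_s=G^\circ\times^{B_L}U_L\to G,\qquad [h,u]\mapsto hsuh^{-1}.
\]

\begin{lem}\label{l:puncture}
This map is standard on each stratum $\{h\in BwB\}$.
\end{lem}

\begin{proof}
Consider $U\times^{U_L}U_L\to sU$, $[x,u]\mapsto xsux^{-1}$. It is bijective by the Jordan decomposition, because the semisimple elements of $sU$ are all $U$-conjugate. It is \'etale, because $\Ad(su)-1$ is invertible on the non-trivial eigenspaces of $s$ in $\Lie U$, and the remaining eigenspace is $\Lie U_L$. So it is an isomorphism.

It follows that $B\times^{B_L}U_L\simeq(T/T_L)\times U$. The stratum is therefore $U_w\times(T/T_L)\times U$, and the map is
\[
(v,\tau,x)\mapsto vw\,(\tau s\tau^{-1})\,x\,w^{-1}v^{-1}.
\]
Write $x=v'x'$ with $v'\in U_{w^{-1}}$ and $x'\in U^{w^{-1}}$. The image then lies in $vw\,s\,(s^{-1}\tau s\tau^{-1})\,v'w^{-1}U$. Here $U_s=1$, and $\tau\mapsto s^{-1}\tau s\tau^{-1}$ is a homomorphism $T/T_L\to T$. Now apply \S\ref{s:move}.
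\end{proof}

\begin{prop}\label{p:flags}
Let $s_1,\dots,s_n$ be semisimple and let $s_{n+1}=1$. Then the fibre $\widetilde\bR$ over $1$ of the product map $G^{2g}\times\prod_{j=1}^{n+1}\widetilde C_{s_j}\to G$ is Tate.
\end{prop}

\begin{proof}
Let $\phi:G^{2g}\times\prod_{j=1}^n\widetilde C_{s_j}\to G$ be the product map without the last factor. Since $\widetilde C_1=G^\circ\times^BU$, we have $\widetilde\bR\simeq G^\circ\times^B\phi^{-1}(U)$. By Lemmas \ref{l:handle} and \ref{l:puncture}, the source of $\phi$ has a stratification on whose strata $\phi$ is standard. Lemma \ref{l:deodhar} shows that $\phi^{-1}(U)$ is Tate.
\end{proof}

\section{Arbitrary conjugacy classes}\label{s:unip}
We now remove the flags and prove Theorem \ref{t:R}.

\subsection{The Springer sheaf}
Let $L$ be a connected reductive group and $\cU$ its unipotent variety, which is a finite union of classes. Let $\cS$ be the direct image of $\Ql[2\dim U_L]$ under $L\times^{B_L}U_L\to\cU$. We use two results, valid in every characteristic.
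\begin{enumerate}
\item[(S1)] $\cS$ is a semisimple self-dual perverse sheaf. Its simple summands are of the form $\IC(O,\cL)$, where $O$ is a class and $\cL$ is an irreducible equivariant local system. The multiplicity of $\IC(O,\cL)$ is that of $\cL$ in the top cohomology of the Springer fibre. The sheaf $\IC(O,\Ql)$ occurs for every $O$ \cite[\S6]{Lu84}.
\item[(S2)] If $A$ is an equivariant perverse sheaf on $\cU$, then $H^i_c(U_L,A)=0$ for $i\neq0$. This is a case of the $t$-exactness of parabolic restriction \cite{BY}.
\end{enumerate}
Call $\cL$ \emph{principal} if $\IC(O,\cL)$ occurs in $\cS$. By self-duality, $\cL$ is principal if and only if $\cL^\vee$ is. We write $\cL_O$ for the extension of $\cL$ by zero.

Choose $k_0$ so that each $\cL$ is defined over $k_0$ with finite monodromy. The top cohomology of a Springer fibre is spanned by its components. Hence, for large $k_0$, each principal $\IC(O,\cL)$ is a summand of a Tate twist of $\cS$ over $k_0$. Let $\cT$ be the category of complexes over $k_0$ obtained from $\cS$ by twists, shifts, cones and summands, with $k_0$ allowed to grow. It is stable under tensoring with Tate modules.

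\begin{prop}\label{p:springer}
The sheaf $(\Ql)_O$ lies in $\cT$ for every unipotent class $O$.
\end{prop}

\begin{proof}
Let $\cN$ be the triangulated category over $k$ generated by the non-principal $\IC(O,\cL)$. Write $(A,A')=H^*_c(\cU,A\otimes A')$. We first prove two statements.

(a) \emph{If $A,A'\in\cT$, then $(A,A')$ is Tate.} Up to shift, $(\cS,\cS)$ is the cohomology of the Steinberg variety. This is a bundle over $L/B_L$ whose fibre is stratified by affine spaces.

(b) \emph{If $A\in\cT$ and $A'\in\cN$, then $(A,A')=0$.} We may take $A=\cS$ and $A'$ simple and non-principal. Project to $L/B_L$ and use (S2). This gives
\[
H^i_c(\cU,\cS\otimes A')\simeq H^{i+2\dim U_L}(L/B_L)\otimes H^0_c(U_L,A').
\]
For $i=0$ the left side is dual to $\Hom(A',\cS)=0$, while the first factor on the right is non-zero. So $H^0_c(U_L,A')=0$, and (b) follows.

We now show, by induction on $\dim O$, that $\cL_O\in\cT$ if $\cL$ is principal and $\cL_O\in\cN$ otherwise. Let $A=\IC(O,\cL)$ and let $O'$ be a class in the boundary of $O$. Write
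\[
\cH^j(A)|_{O'}=\bigoplus_{\cL'}\cL'\otimes M^j_{\cL'},
\]
where the $M^j_{\cL'}$ are Galois modules. It suffices to show that only $\cL'$ of the same kind as $\cL$ occur, and that the $M^j_{\cL'}$ are Tate when $\cL$ is principal. For each $\cL'$ there is a spectral sequence
\[
E_2^{i,j}=H^i_c(O',\cH^j(A)\otimes\cL'^\vee)\ \Longrightarrow\ (A,\cL'^\vee_{O'}).
\]
The term $E_2^{2\dim O',j}$ is a twist of $M^j_{\cL'}$. No differential leaves it, and those entering it come from rows above $j$.

Suppose that some $\cL'$ of the opposite kind occurs, and choose $(j,\cL')$ with $j$ maximal. The higher rows vanish by (b) and the induction hypothesis. So $M^j_{\cL'}$ survives, whereas the abutment is zero by (b). This is a contradiction.

Next let $\cL$ be principal, and suppose that some $M^j_{\cL'}$ is not Tate, with $j$ maximal. The higher rows are Tate by (a) and the induction hypothesis. So the abutment is not Tate, which contradicts (a).

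This completes the induction. The constant sheaf is principal by (S1).
\end{proof}

\subsection{Proof of Theorem \ref{t:R}}
We may replace each $C_j$ by one of its components, which is a $G^\circ$-class. Let $s_ju_j$ be the Jordan decomposition of an element of $C_j$, and put $L_j=C_{G^\circ}(s_j)^\circ$. Our assumption on $G$ ensures that $u_j\in L_j$. Let $O_j\subset\cU_j$ be the $L_j$-class of $u_j$. Add $s_{n+1}=1$ and $O_{n+1}=\{1\}$. Let
\[
\mathbf M\subset G^{2g}\times\prod_{j=1}^{n+1}(G^\circ\times\cU_j)
\]
be defined by $\prod_i[a_i,b_i]\prod_jh_js_jx_jh_j^{-1}=1$, where $(h_j,x_j)\in G^\circ\times\cU_j$. For complexes $K_j$ on $\cU_j$, consider
\begin{equation}\label{eq:multi}
H^*_c\bigl(\mathbf M,\ K_1\boxtimes\dots\boxtimes K_{n+1}\bigr).
\end{equation}

The map $(h,[l,u])\mapsto[hl,u]$ is an $L_j$-torsor $G^\circ\times(L_j\times^{B_{L_j}}U_{L_j})\to\widetilde C_{s_j}$. So if every $K_j$ is the Springer sheaf, then \eqref{eq:multi} is, up to shift, the cohomology of a $\prod_jL_j$-torsor over $\widetilde\bR$. It is Tate by Proposition \ref{p:flags}. Changing one argument at a time, we see that \eqref{eq:multi} is Tate whenever each $K_j$ lies in the category $\cT$ of $L_j$. By Proposition \ref{p:springer}, the locus in $\mathbf M$ where $x_j\in O_j$ for all $j$ is Tate.

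This locus is a torsor under $\prod_j L_j$ over the pullback of $\bR$ along the maps
\[
G^\circ\times^{L_j}O_j=G^\circ/C_{L_j}(u_j)\longrightarrow C_j .
\]
The group $C_{L_j}(u_j)$ has finite index in $C_{G^\circ}(s_ju_j)$. So each of these maps is a finite \'etale cover followed by a universal homeomorphism. By Lemma \ref{l:perm}, $\bR$ is Tate. \qed

\subsection{Proof of Corollary \ref{c:R}}
The closure of a class is stratified by finitely many classes. So the first statement follows from Lemmas \ref{l:perm} and \ref{l:consequences}, with or without closures. Take $\F_q$ large enough that $G$ is split. By Lang's theorem, a Frobenius-stable orbit with finite stabiliser has exactly $|(G/Z)(\F_{q^m})|$ rational points. The number of such orbits is therefore the quotient of $P(q^m)$ by a monic polynomial in $q^m$. It is an integer for every $m$, so the quotient lies in $\bZ[t]$. \qed

\section{Moment maps of symplectic representations}\label{s:moment}
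From now on $k=\bC$. In this section $H$ is a connected reductive group. The trace form $\langle\,,\rangle$ of a faithful representation is non-degenerate on $\fh$ and defines a norm on rational cocharacters.

\subsection{The Hesselink stratification}
Let $N$ be an $H$-module, and let $\Null(N)$ be the set of vectors whose orbit closure contains $0$. A rational cocharacter $\lambda$ gives gradings $N=\bigoplus_{d\in\mathbb Q}N_d$ and $\fh=\bigoplus_d\fh_d$. We write $N_d(\lambda)$ when we need to name $\lambda$. Let $P_\lambda$ be the parabolic subgroup with Lie algebra $\fh_{\geq0}$.

We say that $\lambda$ is \emph{optimal} for $v\neq0$ if $v\in N_{\geq1}(\lambda)$ and $\lambda$ has the least norm among cocharacters with this property. The following facts are in \cite{Kempf,Hesselink} and \cite[\S12]{Kirwan}.
\begin{enumerate}
\item[(H1)] Every non-zero $v\in\Null(N)$ has an optimal $\lambda$. The group $P_\lambda$ depends only on $v$ and contains the stabiliser of the line $\bC v$. Each maximal torus of $P_\lambda$ contains exactly one optimal cocharacter.
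\item[(H2)] $\lambda$ is optimal for $v\in N_{\geq1}$ if and only if it is optimal for the component $v_1\in N_1$. Such $v_1$ form an open subset $N_1^{\mathrm{opt}}$ of $N_1$.
\item[(H3)] $\Null(N)$ is stratified by $\{0\}$ and the varieties $H\times^{P_\lambda}(N_1^{\mathrm{opt}}\times N_{>1})$, where $\lambda$ runs over finitely many conjugacy classes.
\end{enumerate}

\subsection{Graded pieces of the zero fibre}
Let $(V,\omega)$ be a symplectic $H$-module. Its moment map $\mu:V\to\fh$ is defined by $\langle z,\mu(v)\rangle=\frac12\omega(zv,v)$.

\begin{lem}\label{l:onto}
If $\lambda$ is optimal for $v_1\in V_1$, then $d\mu_{v_1}:V_d\to\fh_{d+1}$ is surjective for every $d>0$.
\end{lem}

\begin{proof}
We have $\langle z,d\mu_{v_1}(v)\rangle=\omega(zv_1,v)$. If $z\in\fh_{-d-1}$ is orthogonal to the image, then $zv_1\in V_{-d}$ is orthogonal to $V_d$. So $zv_1=0$. By (H1), $z\in\fh_{\geq0}$, and hence $z=0$.
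\end{proof}

Let $\Lambda$ be a non-empty finite set of commuting rational cocharacters. Its centraliser $H_\Lambda$ is connected and reductive. For $\lambda\in\Lambda$, put
\[
V_\Lambda=\bigcap_{\lambda'\in\Lambda}V_1(\lambda'),\qquad Q_\Lambda=V_\Lambda\cap\mu^{-1}(0),\qquad Q_\Lambda^\lambda=\{v\in Q_\Lambda\mid\lambda\text{ is optimal for }v\}.
\]

\begin{lem}\label{l:Q}
$Q_\Lambda$ is Tate.
\end{lem}

\begin{proof}
Let $\fa=\bigcap_{\lambda\in\Lambda}\fh_{-2}(\lambda)$. The map $\mu$ sends $V_\Lambda$ into $\bigcap_\lambda\fh_2(\lambda)$, which is dual to $\fa$. Therefore
\[
I=\{(z,v)\in\fa\times V_\Lambda\mid\langle z,\mu(v)\rangle=1\}
\]
is an affine bundle over $V_\Lambda\setminus Q_\Lambda$. It is enough to show that $I$ is Tate.

The group $H_\Lambda$ has finitely many orbits on $\fa$, by the usual argument of Richardson and Vinberg. Indeed, every $z\in\fa$ is nilpotent, and $[\fh,z]\cap\fa=[\Lie H_\Lambda,z]$. So the $H_\Lambda$-orbits are open in the intersection of $\fa$ with each of the finitely many nilpotent orbits of $H$.

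Over the orbit of $z$, the variety $I$ is an associated bundle with fibre $\{v\in V_\Lambda\mid\frac12\omega(zv,v)=1\}$. This fibre is empty or is the product of an affine space and a quadric $\mathrm O_r/\mathrm O_{r-1}$. So it is Tate, and Lemma \ref{l:perm} applies.
\end{proof}

\begin{prop}\label{p:Q}
$Q_\Lambda^\lambda$ is Tate for every $\lambda\in\Lambda$.
\end{prop}

\begin{proof}
We use induction on $\dim V_\Lambda$, and may assume that $Q^\lambda_\Lambda$ is non-empty. Every vector of $V_\Lambda$ is null for $H_\Lambda$. If $0\neq v\in V_\Lambda$, then $\Lambda$ preserves the line $\bC v$. By (H1), $v$ has an optimal cocharacter that commutes with $\Lambda$. So for cocharacters of $H_\Lambda$, being optimal for $v$ means the same in $H_\Lambda$ as in $H$.

Apply (H3) to the $H_\Lambda$-module $V_\Lambda$. Since $\lambda$ is central in $H_\Lambda$, its stratum meets $Q_\Lambda$ in $Q_\Lambda^\lambda$. Let $\lambda'$ label any other non-zero stratum, and put $\Lambda'=\Lambda\cup\{\lambda'\}$. Then $\lambda'$ has smaller norm than $\lambda$. Hence $V_{\Lambda'}\neq V_\Lambda$, since otherwise $\lambda$ would be optimal for no vector of $V_\Lambda$. By induction, $Q^{\lambda'}_{\Lambda'}$ is Tate.

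Grade $V_\Lambda$ by $\lambda'$, and let $v=\sum_{d\geq1}v_d$ with $\lambda'$ optimal for $v_1$. The equation $\mu(v)=0$ in degree $2$ says that $v_1\in Q_{\Lambda'}^{\lambda'}$. In degree $d+1>2$ it has the form
\[
d\mu_{v_1}(v_d)=\text{a function of the }v_{d'}\text{ with }d'<d .
\]
The map $d\mu_{v_1}$ is homogeneous for $\Lambda$. So by Lemma \ref{l:onto}, it maps $V_d\cap V_\Lambda$ onto $\fh_{d+1}\cap\bigcap_{\lambda''\in\Lambda}\fh_2(\lambda'')$, which is where the equation takes values. Solving for the $v_d$ in increasing order of $d$ exhibits the solutions as an iterated affine bundle over $Q^{\lambda'}_{\Lambda'}$.

Thus every stratum other than that of $\lambda$ meets $Q_\Lambda$ in a Tate variety. Lemmas \ref{l:Q} and \ref{l:perm}(i) finish the proof.
\end{proof}

The same elimination, applied to the Hesselink strata of $V$ itself, gives the following.

\begin{cor}
$\mu^{-1}(0)\cap\Null(V)$ is Tate for every symplectic representation $V$.
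\end{cor}

\section{Luna strata of character varieties}\label{s:luna}
In this section we prove Theorem \ref{t:X}. We allow each $C_j$ to be a finite union of semisimple classes. Then $Y$ is smooth and affine, and $\bR$ is Tate by Theorem \ref{t:R}. Let $\pi:\bR\to\bX$ be the quotient map. We equip $\fg$ with the trace form of a faithful representation. It is non-degenerate on the Lie algebra of every reductive subgroup.

\subsection{Recollections on invariant theory}
For a reductive subgroup $H\subset G$, put
\[
\Omega_H=\{\rho\in\bR\mid G\rho\text{ is closed and }C_G(\rho)=H\},\qquad\bX_H=\pi(\Omega_H),\qquad\bR_H=\pi^{-1}(\bX_H).
\]
We use the following facts.
\begin{enumerate}
\item[(L1)] The non-empty $\bX_H$, for $H$ up to conjugacy, stratify $\bX$. The map $\Omega_H\to\bX_H$ is a torsor under $N_G(H)/H$. The set $G\cdot\Omega_H$ is closed in $\bR_H$ and isomorphic to $G\times^{N_G(H)}\Omega_H$ \cite[III]{Luna}.
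\item[(L2)] The orbit of $\rho$ is closed if and only if the Zariski closure of $\rho(\Gamma)$ is reductive \cite[Theorem 3.6]{Richardson}.
\item[(L3)] Let $Y_1\to Y_2$ be an equivariant map of affine schemes of finite type with an action of a reductive group. Suppose that it is \'etale at a point $y$, that $y$ and its image have closed orbits, and that they have equal stabilisers. Then, over a neighbourhood of the image of $y$ in the quotient of $Y_1$, the map of quotients is \'etale and $Y_1$ is the pullback of $Y_2$. This is Luna's fundamental lemma \cite[II.2]{Luna}; see \cite[Proposition 4.13]{AHR} for this generality.
\item[(L4)] For every closed subgroup $K\subset G$, the fixed locus $(G/K)^H$ is a finite union of $C_G(H)$-orbits, each open and closed in it. Indeed, since $H$ is reductive, the fixed locus is smooth and $\fg^H$ maps onto each of its tangent spaces.
\end{enumerate}

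\subsection{A bilinear form on cocycles}
Let $E$ be a vector space with a non-degenerate form $\langle\,,\rangle$. Put $\varepsilon=1$ if the form is symmetric and $\varepsilon=-1$ if it is alternating. Let the free group on the $a_i,b_i,c_j$ act on $E$ by isometries, with each $c_j$ semisimple. We do not yet impose the relation $r=\prod_i[a_i,b_i]\prod_jc_j=1$.

Let $Z^1(E)$ be the space of cocycles $u$ with $u(c_j)\in(1-c_j)E$ for all $j$. Define
\[
d:E\to Z^1(E),\quad de(\gamma)=e-\gamma e,\qquad\qquad\delta:Z^1(E)\to E,\quad\delta u=u(r).
\]
Expand $\delta u$ as an ordered sum $\sum_m\eta_m$ of $4g+2n$ terms, as follows. For each factor $[a,b]$ or $c$ of $r$, let $\gamma$ be the product of the preceding factors.
\begin{itemize}
\item A factor $[a,b]$, with $x=u(a)$ and $y=u(b)$, contributes $\gamma x$, $\gamma ay$, $-\gamma aba^{-1}x$, $-\gamma[a,b]y$.
\item A factor $c$, with $u(c)=(1-c)e$ and $e\in(1-c)E$, contributes $\gamma e$, $-\gamma ce$.
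\end{itemize}
Set
\[
\kappa(u,u')=\sum_{m<m'}\langle\eta_m,\eta'_{m'}\rangle+\frac12\sum_m\langle\eta_m,\eta'_m\rangle .
\]
This is a version of the cup product formulas in \cite{Goldman,AMM}. We need the whole bilinear form, and we need it away from the locus $r=1$.

\begin{lem}\label{l:kappa}
The form $\kappa$ is non-degenerate, and
\[
\kappa(u,u')+\varepsilon\kappa(u',u)=\langle\delta u,\delta u'\rangle,\qquad\kappa(de,u)=\langle e,\delta u\rangle .
\]
\end{lem}

\begin{proof}
The first identity is immediate. The form is block triangular, with one diagonal block for each factor of $r$. The block of $c$ is $\langle e,(1-c)e'\rangle$, which is non-degenerate on $(1-c)E$. With $x''=x'+b^{-1}y'$, the block of $[a,b]$ is
\[
\langle x,\ (1-aba^{-1})x''+ay'\rangle+\langle y,\ y'-ba^{-1}x''\rangle .
\]
If both second arguments vanish, then $y'=ba^{-1}x''$ and so $x''=0$. Hence this block is non-degenerate too.

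Substituting $de$ in the first argument, one finds that the block of a factor $r'$ of $r$ equals $\langle e,u(r')\rangle$. The terms pairing the earlier factors with $r'$ add up to
\[
\langle e-\gamma e,\gamma u(r')\rangle=\langle e,\gamma u(r')\rangle-\langle e,u(r')\rangle .
\]
Summing over $r'$ gives $\langle e,\delta u\rangle$.
\end{proof}

\subsubsection{}\label{s:VE}
Suppose now that $r$ acts trivially, so that $\delta d=0$. By the lemma, $\im\delta=(E^\Gamma)^\perp$, and $\ker\delta$ is both the left and the right orthogonal of $\im d$. So $\kappa$ induces a non-degenerate $(-\varepsilon)$-symmetric form on
\[
V(E)=\ker\delta/\im d .
\]

\subsubsection{}
Take $\rho\in\Omega_H$ and $E=\fg$. Then $Z^1(\fg)=T_\rho Y$, the map $d$ is the derivative of the orbit map, and $\delta$ is the derivative of $f$. We have $\ker d=\fh$ and $\im\delta=\fh^\perp$. The space $V_\rho=V(\fg)$ is a symplectic $H$-module. Let $\mu$ be its moment map. The next lemma is Goldman's description of the quadratic obstruction \cite{Goldman}.

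\begin{lem}\label{l:hessian}
For $z\in\fh$, the function $\langle z,\log f\rangle$ has a critical point at $\rho$. Its quadratic term, restricted to $\ker\delta$, is $u\mapsto\langle z,\mu(u)\rangle$.
\end{lem}

\begin{proof}
The first claim holds because $\im\delta=\fh^\perp$. So we may compute the quadratic term along any curve with tangent vector $u$. Use the curve with components $\exp(tx)a$, $\exp(ty)b$ and $\exp(te)c\exp(-te)$. Along it, $f=\prod_m\exp(t\eta_m)$. The coefficient of $t^2$ in $\log f$ is $\frac12\sum_{m<m'}[\eta_m,\eta_{m'}]$. Now $z$ is fixed by $\Gamma$, and $\langle[z,\eta],\eta\rangle=0$ for all $\eta$. So the pairing of this coefficient with $z$ is $\frac12\kappa(zu,u)$.
\end{proof}

\subsection{Orientations}
Fix a connected component $\Omega$ of $\Omega_H$. The $V_\rho$ form a bundle of symplectic $H$-modules on $\Omega$, \'etale locally isomorphic to a fixed one $V$. Its structure group $\Sp(V)^H$ may be disconnected, and this could produce monodromy (see \S\ref{s:orient}). We show that it does not.

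\begin{lem}\label{l:orient}
The structure group of this bundle reduces to $(\Sp(V)^H)^\circ$.
\end{lem}

\begin{proof}
By Schur's lemma, $\Sp(V)^H$ is a product of general linear, symplectic and orthogonal groups. The orthogonal factors act on the multiplicity spaces of the irreducible $H$-modules $W$ of symplectic type. For such $W$, the space $E=\Hom_H(W,\fg)$ is a symplectic module for $C_G(H)$. The multiplicity space of $W$ in $V_\rho$ is $V(E)$, with the symmetric form $\kappa$. We must find a section of $\det V(E)$ over $\Omega$ of constant non-zero norm.

The action on $E$ gives a map $\Omega\to Y_E=\Sp(E)^{2g}\times\prod_jC'_j$, where the $C'_j$ are semisimple classes of $\Sp(E)$. The variety $Y_E$ is simply connected, because $\Sp(E)$ is simply connected and its semisimple elements have connected centralisers. The bundle $Z^1(E)$ and the non-degenerate form $\kappa$ are defined on all of $Y_E$. The generators of $\det Z^1(E)$ on which $\det\kappa$ equals $1$ form an \'etale double cover of $Y_E$. This cover has a section.

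On $\Omega$, the subspace $E^\Gamma=\Hom_H(W,\fh)$ is constant. So $\im d\simeq E/E^\Gamma$ and $Z^1(E)/\ker\delta\simeq(E^\Gamma)^\perp$ are trivial bundles. By Lemma \ref{l:kappa}, $\kappa$ pairs them by a constant pairing, in either order. Consider the Gram matrix of $\kappa$ in a basis adapted to $\im d\subset\ker\delta\subset Z^1(E)$. By \S\ref{s:VE}, it is block anti-triangular. Its determinant is therefore a non-zero constant times that of $\kappa$ on $V(E)$. The section above thus gives the required section of $\det V(E)$.
\end{proof}

\subsection{The preimage of a stratum}

\begin{prop}\label{p:key}
If $\Omega_H$ is Tate, then so is $\bR_H$.
\end{prop}

\begin{proof}
By (L1), $\Omega_H\times_\bX\bR$ is a torsor over $\bR_H$. So it suffices to show that $\Omega\times_\bX\bR$ is Tate for each connected component $\Omega$ of $\Omega_H$.

\emph{Step 1: frames.} Embed $Y$ as a closed invariant subvariety of a $G$-module $D$. For $\rho\in\Omega$ we have a flag of $H$-modules
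\[
\im d\subset\ker\delta\subset T_\rho Y\subset D .
\]
Its graded pieces are $\fh^\perp$ (through $d$), then $V_\rho$, then $\fh^\perp$ (through $\delta$), and finally a module isomorphic to a fixed $D'$. Let $\tO$ be the variety of pairs $\xi=(\rho,\iota)$, where
\[
\iota:\fh^\perp\oplus V\oplus\fh^\perp\oplus D'\to D
\]
is an isomorphism of $H$-modules that splits this flag. We require $\iota$ to induce the given identifications on the two pieces $\fh^\perp$. On $V$, we require it to induce a symplectic isomorphism belonging to a fixed reduction as in Lemma \ref{l:orient}.

Then $\tO\to\Omega$ is a torsor under an extension of $(\Sp(V)^H)^\circ\times\GL(D')^H$ by a unipotent group. This group is connected, so $\tO$ is Tate. It suffices to show that $\tO\times_\bX\bR$ is Tate.

\emph{Step 2: slices.} Let $N=V\oplus\fh^\perp$ be the sum of the two middle summands, and put
\[
\Sigma=\{(\xi,v,e)\in\tO\times N\times D'\mid\rho+\iota(0,v,e)\in Y\}.
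\]
The affine space $\rho+\iota(N\oplus D')$ is transverse to $Y$ at $\rho$, and the intersection has tangent space $\iota(N)$. Hence the projection $\Sigma\to\tO\times N$ and the action map $G\times^H\Sigma\to\tO\times Y$ are \'etale along the zero section $v=e=0$.

Let $\Sigma^0$ be the set of points of $\Sigma$ whose $H$-orbit closure meets the zero section. Apply (L3) to both maps, over affine open subsets of $\tO$, and restrict to the image of the zero section in the quotients. We get isomorphisms
\[
\Sigma^0\simeq\tO\times\Null(N),\qquad G\times^H\Sigma^0\simeq\tO\times_{Y\git G}Y .
\]
Let $\psi_\xi:\Null(N)\to Y$ be the resulting family of $H$-equivariant maps. The $H$-orbit of $f(\psi_\xi(v))$ has $1$ in its closure, so this element is unipotent. Thus
\[
F_\xi(v)=\log f(\psi_\xi(v))\in\fg
\]
is an $H$-equivariant morphism in $(\xi,v)$. We have $\tO\times_\bX\bR\simeq G\times^H\cZ$, where
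\[
\cZ=\{(\xi,v)\in\tO\times\Null(N)\mid F_\xi(v)=0\}.
\]
It remains to prove that $\cZ$ is Tate.

\emph{Step 3: solving the equations.} Apply (H3) to the action of $H^\circ$ on $N$. Then $\cZ$ is stratified by $\tO\times\{0\}$ and the varieties $H^\circ\times^{P_\lambda}\cZ_\lambda$, where $\cZ_\lambda$ is the part of $\cZ$ with $v\in N_1^{\mathrm{opt}}\times N_{>1}$.

Fix $\lambda$. On the linear space $N_{\geq1}$, the map $F_\xi$ is polynomial and commutes with $\lambda$. Near $0$, it is the restriction of $\log f$ written in the local coordinates $N$ on the slice. Its linear term is therefore the projection $N\to\fh^\perp$. By Lemma \ref{l:hessian}, the $\fh$-component of its quadratic term restricts to $\mu$ on $V$.

Write a vector of $N_{\geq1}$ as $\sum_{d\geq1}(v_d+x_d)$, with $v_d\in V_d$ and $x_d\in\fh^\perp_d$. Let $F'_d$ and $F''_d$ be the components of $F_\xi$ in $\fh_d$ and $\fh_d^\perp$. In each monomial of these components, the weights of the variables add up to $d$. All weights are at least $1$. Hence $F''_1=x_1$, and $F'_d=0$ for $d<2$. Once $x_1=0$, we have $F'_2=\mu(v_1)$. So these equations say exactly that $x_1=0$ and $v_1\in Q^\lambda_{\{\lambda\}}$.

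The remaining components come in pairs indexed by $d>1$:
\begin{align*}
F''_d&=x_d+(\text{a function of $\xi$ and the variables of weight $<d$}),\\
F'_{d+1}&=d\mu_{v_1}(v_d)+(\text{a function of $\xi$, $x_d$ and the variables of weight $<d$}).
\end{align*}
For the second line, note that a non-linear monomial of weight $d+1$ can contain a variable of weight at least $d$ only if it is bilinear in the weights $1$ and $d$.

We solve these equations in increasing order of $d$. The first determines $x_d$. By Lemma \ref{l:onto}, the second confines $v_d$ to an affine subspace of constant dimension. So $\cZ_\lambda$ is an iterated affine bundle over $\tO\times Q^\lambda_{\{\lambda\}}$. It is Tate by Proposition \ref{p:Q}, and hence so is $\cZ$.
\end{proof}

\subsection{Proof of Theorem \ref{t:X}}
By (L1) and Lemma \ref{l:perm}, it suffices to prove that every $\Omega_H$ is Tate. We prove this for all $G$, all $(C_j)$ and all $H$ at once. The induction is on $M=C_G(H)$, ordered first by dimension and then by number of components.

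We may assume that $\Omega_H$ is non-empty. Then $H=C_G(M)$, because $H$ is the centraliser of a subset of $M$. In particular, $H\cap M=Z(M)$.

\subsubsection{}
By (L4), each $C_j\cap M$ is a finite union of semisimple classes of the reductive group $M$. So the fixed locus $\bR'=\bR^H$ is a representation variety for $M$. It is Tate by Theorem \ref{t:R}.

Consider the preimages $\bR'_{K}$ of the Luna strata of $\bR'\git M$. Every $K$ that occurs contains $Z(M)$. If $K\neq Z(M)$, then $C_M(K)$ is a proper subgroup of $M$. By induction and Proposition \ref{p:key}, $\bR'_K$ is then Tate. Lemma \ref{l:perm}(i) shows that the remaining piece $\bR^*=\bR'_{Z(M)}$ is Tate.

A closed orbit with stabiliser $Z(M)$ has the largest possible dimension, so it is not in the closure of another orbit. Thus $\bR^*$ consists of the points of $\bR'$ with closed $M$-orbit and with stabiliser $Z(M)$ in $M$. By (L2), these points have closed $G$-orbits, and $\Omega_H\subset\bR^*$.

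\subsubsection{}
Stratify $\bR^*$ by its intersections with the $\bR_{H'}$, that is, by the conjugacy class of the stabiliser in $G$. All these stabilisers contain $H$. So the stratum of the class of $H$ is $\Omega_H$.

Consider another class $H'$. By (L1), the $H$-fixed locus of $G\cdot\Omega_{H'}$ maps to $(G/N_G(H'))^H$. By (L4), it is a finite disjoint union of open and closed subsets
\[
M\times^{N_M(H'')}\Omega_{H''},
\]
where $H''$ is conjugate to $H'$ and strictly contains $H$. Such a subset lies in $\bR^*$ if $H''\cap M=Z(M)$, and is disjoint from $\bR^*$ otherwise.

If $\Omega_{H''}$ is non-empty, then $H''=C_G(C_G(H''))$. Since $H''\neq H$, the group $C_G(H'')$ is a proper subgroup of $M$. By induction $\Omega_{H''}$ is Tate, and so is the displayed subset.

Hence $\bR^*$ and all its strata other than $\Omega_H$ are Tate. By Lemma \ref{l:perm}(i), $\Omega_H$ is Tate. \qed

\medskip
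Corollary \ref{c:X} now follows from Lemmas \ref{l:perm}(i) and \ref{l:consequences}. For connected $G$, the irreducible locus is the union of the $\bX_H$ with $H/Z(G)$ finite.

\section{Examples}
We end with three illustrations. None of them is used in the proofs.

\subsection{The base change is necessary}\label{s:base}
Let $(G,g,n)=(\PGL_3,1,0)$. Then $|\bR(\F_q)|/|G(\F_q)|$ is the number of conjugacy classes of $G(\F_q)$, namely
\[
q^2+q+\gcd(3,q-1)-1 .
\]
If $p\equiv2\bmod3$, then $\bR$ is polynomial count over $\F_{p^2}$ but not over $\F_p$.

\subsection{The role of orientations}\label{s:orient}
Let $H=\SL_2$ and $V=\bC^2\otimes\bC^2$, where $H$ acts on the first factor and the second factor is orthogonal. Then $\mu^{-1}(0)\cap\Null(V)$ is the union of two planes $\bC^2\otimes l$, one for each isotropic line $l$. The group $\Sp(V)^H=\mathrm O_2$ exchanges them. So an arbitrary family of such cones over a Tate base can carry the cohomology of a double cover of that base. Lemma \ref{l:orient} rules this out for character varieties.

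\subsection{A consistency check for $\SL_2$}
Let $G=\SL_2$, $n=0$ and $g\geq2$. Put $e=2g-2$, and let $q$ be odd. There are three strata.
\begin{itemize}
\item For $H=G$ there are $2^{2g}$ points. Each fibre of $\pi$ has $1+(q+1)(q^{2g}-1)$ rational points.
\item For $H=T$ the fibre is $G\times^T(\bA^e\cup\bA^e)$, where the two spaces meet at the origin. There are $\frac12((q-1)^{2g}-2^{2g})$ rational points with split stabiliser, each with $(q^2+q)(2q^e-1)$ points in its fibre. There are $\frac12((q+1)^{2g}-2^{2g})$ with non-split stabiliser, each with $q^2-q$ points in its fibre.
\item Over the remaining stratum, $\pi$ is a $\PGL_2$-torsor.
\end{itemize}
Frobenius' formula gives $|\bR(\F_q)|$ from the character degrees of $\SL_2(\F_q)$. Subtracting the first two contributions, we find
\begin{multline*}
|\bX(\F_q)|=(q^3-q)^e+(q^2-1)^e-q(q^2-q)^e-2^{2g}q^e\\
+\tfrac12q^e(q+2^{2g}-1)\bigl((q+1)^e+(q-1)^e\bigr)+\tfrac12q\bigl((q+1)^{e+1}+(q-1)^{e+1}\bigr).
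\end{multline*}
This agrees with the $E$-polynomial in \cite{MM,BH}. For $g=2$ it is $q^6+17q^4+q^2+1$.

\end{document}
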